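\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\length}{\ell}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\yy}{\mathfrak{y}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm*}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\begin{document}

\title[Hilbert functions of complete intersections]{Hilbert functions of isolated complete intersection singularities have arbitrary shape}
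\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We settle the monotonicity problem for Hilbert functions of local complete intersections in all positive dimensions: monotonicity fails, even up to a constant factor, and in dimension at least two it fails for normal isolated singularities. In fact, for each $d\geq 1$, every continuous function $[0,1]\to[0,\infty)$ is, after rescaling the axes, a uniform limit of segments of Hilbert functions of $d$-dimensional isolated complete intersection singularities. The examples are small perturbations of rings that are very far from being complete intersections.
\end{abstract}

\section{Introduction}

The Hilbert function $H_R(t)=\length(\m^t/\m^{t+1})$ of a local ring $(R,\m)$ counts the minimal generators of the powers of $\m$. It is non-decreasing whenever the tangent cone $\gr(R)=\bigoplus \m^t/\m^{t+1}$ has positive depth. However, even a complete intersection of large dimension can have a tangent cone of depth zero. It is an old problem to decide which hypotheses on $R$ itself force $H_R$ to grow.

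Most of the work on this problem concerns curves. Herzog and Waldi \cite{HerzogWaldi} found a one-dimensional Cohen--Macaulay ring whose Hilbert function decreases at some step, and reduced examples were given by Orecchia \cite{Orecchia}. Elias \cite{Elias}, answering a question of Sally, proved that there are no equicharacteristic examples of embedding dimension three. Rossi \cite[Problem 4.9]{Rossi} asked whether the Gorenstein property suffices. Oneto, Strazzanti and Tamone \cite{OST} showed that it does not, and that the difference $H_R(t)-H_R(t+1)$ can be arbitrarily large. All these examples have dimension one. We know of no published Gorenstein example of larger dimension.

For complete intersections the expected answer has been positive. Puthenpurakal \cite[Corollary 3.5]{Put05} proved that a complete intersection of positive dimension and codimension two has a non-decreasing Hilbert function. In \cite{Put14,Put19} he records as a long-standing conjecture that this holds for complete intersection curves of any codimension. Elias, Rossi and Valla \cite{ERV} discuss the wider problem of describing the Hilbert functions of local complete intersections.

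The monotonicity statement becomes weaker, and so harder to refute, as the dimension grows. Indeed, dividing by a nonzerodivisor in $\m^N$ does not change $H_R(t)$ for $t<N$, so monotonicity in dimension $d$ implies monotonicity in dimension $d+1$. In the other direction, adjoining a variable replaces $H_R$ by its sequence of partial sums, which is increasing. Thus examples of curves do not decide the problem in any dimension $d\geq 2$.

We show that the statement fails in every dimension. Moreover, up to scaling, positivity is the only restriction on the shape of a segment of the Hilbert function.

\begin{mainthm*}[Theorem \ref{main}]
Let $k$ be a field, let $d\geq 1$, let $\varphi\colon[0,1]\to[0,\infty)$ be continuous, and let $\delta>0$. Then there are infinitely many pairwise non-isomorphic $d$-dimensional isolated complete intersection singularities over $k$, all with the same tangent cone, whose Hilbert function $H$ satisfies
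\[
\left|\frac{H(n+i)}{Z}-\varphi\Big(\frac{i}{w}\Big)\right|<\delta \qquad\text{for } i=0,1,\dots,w,
\]
for some integers $n\geq 0$ and $w\geq 1/\delta$ and some real number $Z>0$.
\end{mainthm*}

For example, given $d\geq 2$ and any constant $C$, there is a normal complete intersection domain of dimension $d$ in which some power of $\m$ needs more than $C$ times as many generators as a higher power. Such a collapse can be repeated any finite number of times in one ring. For $d\geq 4$ the ring is factorial.

Our starting point is the idea, studied by Srinivas and Trivedi \cite{SrinivasTrivedi} and by Ma, Quy and Smirnov \cite{MQS}, of changing a ring by adding terms of high order to its equations while keeping its Hilbert function. The theorem of \cite{MQS} says that for a filter-regular sequence the whole tangent cone is kept. We perturb twice. The first perturbation is applied to a sequence that is far from regular. It makes the sequence regular and, for elementary reasons, keeps the Hilbert function in any preassigned finite range. From then on the tangent cone is frozen, by the argument of \cite{MQS}, and a second perturbation produces infinitely many isolated singularities with that tangent cone.

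Therefore it suffices to realize $\varphi$ by an arbitrary ring with $d$ more variables than equations. It is not hard to realize $\varphi$ if any number of equations is allowed. The main new step is a way of adding as many variables as we like without disturbing the shape. Given an ideal $I$ of a curve, we construct an ideal in a power series ring over the curve whose Hilbert function is roughly the \emph{product} of a polynomial and the Hilbert function of $I$. Beforehand, we move the relevant segment to such high degrees that the polynomial is almost constant along it.

The codimension of our examples is large, and the changes in their Hilbert functions are spread over many degrees. This leaves the following open.

\begin{question}
For $d\geq 2$, what is the least codimension of a $d$-dimensional complete intersection whose Hilbert function decreases at some step? Is there a complete intersection of positive dimension with $H_R(t+1)<H_R(t)/2$ for some $t$?
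\end{question}

Section~2 contains the results on perturbations that we need and a lemma on adjoining roots. The Main Theorem is proved in Section~3, and its consequences for monotonicity are drawn in Section~4.

\section{Preliminaries}

We fix a field $k$. Unless stated otherwise, a ring is a complete Noetherian local $k$-algebra with residue field $k$, and isomorphisms are isomorphisms of $k$-algebras. If $J$ is an $\m$-primary ideal of $(A,\m)$, we put $J^t=A$ for $t\leq 0$ and
\[
H_J(t)=\length(J^t/J^{t+1}).
\]
Thus $H_J(t)=0$ for $t<0$, and $H_A=H_{\m}$. We write $\reg G$ for the Castelnuovo--Mumford regularity of a standard graded algebra $G$. Averages over finite sets are written as expectations $\EE$.

\begin{definition}
A {\it presentation} of a ring $A$ is an isomorphism $A\cong S/(f_1,\dots,f_c)$, where $S=k[[X_1,\dots,X_m]]$ and the $f_i$ lie in the maximal ideal $\n$ of $S$. Its {\it virtual dimension} is $m-c$.
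\end{definition}

The virtual dimension may be negative, and it depends on the presentation: repeating an equation lowers it by one. It is at most $\dim A$, with equality exactly when $f_1,\dots,f_c$ is a regular sequence. In that case $A$ is a {\it complete intersection}, say of dimension $d$, and we let $\Jac(A)\subseteq A$ be the ideal generated by the $c\times c$ minors of the Jacobian matrix. This is the $d$-th Fitting ideal of the module of continuous differentials, so it does not depend on the presentation. We call $A$ an {\it isolated complete intersection singularity} if $A/\Jac(A)$ has finite length. Then $A$ is regular on the punctured spectrum.

We use the following form of the results of Ma, Quy and Smirnov.

\begin{theorem}[\cite{MQS}]\label{one element}
Let $(S,\n)$ be any Noetherian local ring, let $f\in\n$ be a nonzerodivisor, and let $G=\gr(S/(f))$. Then $\gr(S/(f+\varepsilon))\cong G$ for all $\varepsilon\in\n^{\reg G+2}$.
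\end{theorem}

Indeed, \cite[Theorem 3.3]{MQS} gives the conclusion for $\varepsilon\in\n^{a+1}$, where $a$ is the Artin--Rees number of $(f)$ with respect to $\n$, and $a\leq\reg G+1$ by \cite[Theorems 2.7 and 2.8]{MQS}.

The admissible order depends only on $G$, which the perturbation preserves. So the theorem can be applied to one equation after another, as in \cite{MQS}. For the next statement without an explicit order see \cite{SrinivasTrivedi}, and for a sharper order see \cite{QuyTrung}.

\begin{corollary}\label{frozen}
Let $f_1,\dots,f_c\in\n$ be a regular sequence in $S=k[[X_1,\dots,X_m]]$, and let $G=\gr(S/(f_1,\dots,f_c))$. Then for all $\varepsilon_1,\dots,\varepsilon_c\in\n^{\reg G+2}$ we have
\[
\gr(S/(f_1+\varepsilon_1,\dots,f_c+\varepsilon_c))\cong G.
\]
\end{corollary}
\begin{proof}
The element $f_1$ is a nonzerodivisor on $S/(f_2,\dots,f_c)$. By Theorem \ref{one element}, the ring $S/(f_1+\varepsilon_1,f_2,\dots,f_c)$ has tangent cone $G$. In particular it has dimension $m-c$, so the new sequence is again regular. We may therefore repeat the argument with $f_2$, and so on.
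\end{proof}

The next lemma is a standard form of Bertini's theorem.

\begin{lemma}\label{bertini}
Let $f_1,\dots,f_c\in\n\subseteq S=k[[X_1,\dots,X_m]]$, where $1\leq c<m$, and let $\nu\geq 1$. There are polynomials $f_i'\equiv f_i \bmod \n^\nu$ such that $S/(f_1',\dots,f_c')$ is an isolated complete intersection singularity of dimension $m-c$.
\end{lemma}
\begin{proof}
It is enough to arrange that the Jacobian matrix of the $f_i'$ has rank $c$ at every geometric point of $V(f_1',\dots,f_c')\subseteq\mathbb A^m$ other than the origin. Then this scheme has dimension $m-c$ also at the origin, and its Jacobian ideal is supported there.

Suppose that $k$ is infinite. Truncate each $f_i$ below degree $\nu$, and add to it a form of degree $\nu$ and a form of degree $\nu+1$. At any geometric point other than the origin, such sums of forms realize all values and first derivatives. Hence the condition that all $f_i'$ vanish at the point and that the Jacobian has rank less than $c$ there has codimension $c+(m-c+1)=m+1$ in the space of choices. As the point varies in dimension $m$, the bad choices lie in a proper closed subset. So there is a good choice over $k$.

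Suppose that $k$ is finite. A special case of Poonen's theorem \cite[Theorem 1.2]{Poonen} says the following. If $V\subseteq\mathbb A^m\setminus\{0\}$ is a smooth locally closed subscheme of pure dimension $a\geq 1$, then every class modulo $(X_1,\dots,X_m)^\nu$ contains a polynomial that cuts out on $V$ a smooth subscheme of dimension $a-1$. We apply this $c$ times, starting from $\mathbb A^m\setminus\{0\}$.
\end{proof}

Finally, we need a way to pass from the Hilbert function of an ideal to that of a maximal ideal without losing virtual dimension.

\begin{definition}
Let $J$ be an $\m$-primary ideal of $(A,\m)$ with chosen generators $g_1,\dots,g_s$, where $s\geq 2$. For $N\geq 1$ we set
\[
A[J^{1/N}]=A[y_1,\dots,y_s]/(y_1^N-g_1,\dots,y_s^N-g_s).
\]
\end{definition}

This ring is local, and it is free over $A$ with basis $y^\alpha$, $\alpha\in\{0,\dots,N-1\}^s$. A presentation of $A$ gives a presentation of $A[J^{1/N}]$ of the same virtual dimension.

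\begin{lemma}\label{roots}
Let $A'=A[J^{1/N}]$ and $\yy=(y_1,\dots,y_s)\subseteq A'$. Let $U$ be a sum of $s-1$ independent random variables, each uniform on $\{0,\dots,N-1\}$.
\begin{enumerate}
\item For every integer $t$ we have $H_{\yy}(t)=N^{s-1}\,\EE\, H_J\big(\lfloor (t-U)/N\rfloor\big)$.
\item If $\m^\gamma\subseteq J$ and $N\geq\gamma$, then for every $t\geq 0$ we have
\[
|H_{A'}(t)-H_{\yy}(t)|\leq \gamma N^{s-2}\,\length\big(A/J^{\lfloor t/N\rfloor+1}\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b(u)$ be the number of basis monomials $y^\alpha$ with $|\alpha|=u$. Since $y^{\alpha+N\alpha'}=y^\alpha g^{\alpha'}$, we have $\yy^t=\bigoplus_\alpha y^\alpha J^{\lceil (t-|\alpha|)/N\rceil}$. Therefore
\begin{equation}\label{eq y}
H_{\yy}(t)=\sum_{j\geq 0}b(t-Nj)H_J(j).
\end{equation}
Given $\alpha_1,\dots,\alpha_{s-1}$, exactly one value of $\alpha_s$ makes $t-|\alpha|$ divisible by $N$, and the quotient is $\lfloor (t-\alpha_1-\dots-\alpha_{s-1})/N\rfloor$. This proves (1).

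In the same way, the $t$-th power of the maximal ideal of $A'$ is $\bigoplus_\alpha y^\alpha F_{t-|\alpha|}$, where $F_u=\sum_{j\geq 0}J^j\m^{u-Nj}$. Because $\m^N\subseteq J$, we have
\[
F_{Nj+i}=J^{j+1}+\m^iJ^j\qquad\text{for } j\geq 0,\ 0\leq i\leq N.
\]
For $0\leq i<N$ put $h_{j,i}=\length(F_{Nj+i}/F_{Nj+i+1})$. Then $h_{j,i}=0$ for $i\geq\gamma$, and $\sum_i h_{j,i}=H_J(j)$. Moreover,
\begin{equation}\label{eq m}
H_{A'}(t)=\sum_{j,i}b(t-Nj-i)h_{j,i}.
\end{equation}
The generating function of $b(u)-b(u-1)$ is $(1-z^N)(1+z+\dots+z^{N-1})^{s-1}$, and the coefficients of the second factor lie in $[0,N^{s-2}]$. Hence $|b(u)-b(u-1)|\leq N^{s-2}$. Only indices $j\leq t/N$ contribute to \eqref{eq y} and \eqref{eq m}, so comparing the two sums gives (2).
\end{proof}

\section{The main result}

We first show that perturbation reduces the problem to a count of variables and equations.

\begin{proposition}\label{perturb}
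Suppose that $A$ has a presentation of virtual dimension $d\geq 1$ in which one of the equations is $X_1^b$ with $b\geq 2$. Let $t_0\geq 1$. Then there are infinitely many pairwise non-isomorphic $d$-dimensional isolated complete intersection singularities that have a common tangent cone $G$, with $\dim_kG_t=H_A(t)$ for all $t<t_0$.
\end{proposition}
\begin{proof}
Write $A=S/(f_1,\dots,f_c)$ with $f_1=X_1^b$, and put $f_1'=f_1$. Suppose that $i\leq c$ and that we have chosen a regular sequence $f_1',\dots,f_{i-1}'$. Its minimal primes have positive dimension, so none of them contains $\n^{t_0}$. By prime avoidance for cosets \cite[Theorem 124]{Kaplansky}, some $f_i'\in f_i+\n^{t_0}$ lies outside all of them. In this way we obtain a complete intersection $R_0=S/(f_1',\dots,f_c')$ of dimension $d$. It agrees with $A$ modulo $\n^{t_0}$, so $G=\gr(R_0)$ has the required Hilbert function.

For each $\nu\geq\reg G+2$, Lemma \ref{bertini} gives an isolated complete intersection singularity $R_\nu$ of dimension $d$ whose equations agree with those of $R_0$ modulo $\n^\nu$. By Corollary \ref{frozen}, $\gr(R_\nu)\cong G$.

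The ideal $\Jac(R_0)$ is contained in the nilpotent ideal $X_1^{b-1}R_0$, so $R_0/\Jac(R_0)$ has positive dimension. The rings $R_\nu/\Jac(R_\nu)$ and $R_0/\Jac(R_0)$ agree modulo $\n^{\nu-1}$. Hence
\[
\nu-1\leq\length(R_\nu/\Jac(R_\nu))<\infty,
\]
and the rings $R_\nu$ fall into infinitely many isomorphism classes.
\end{proof}

Next we realize a given shape by an ideal in a Cohen--Macaulay curve, paying no attention to the number of equations. The curve is a quotient of a Nagata idealization; related constructions are used, in a different way, in \cite{OST}.

\begin{lemma}\label{curve}
Let $\varphi\colon[0,1]\to[0,\infty)$ be continuous and let $\delta>0$. There exist a one-dimensional Cohen--Macaulay ring $(Y,\m)$, an $\m$-primary ideal $I=(g_1,\dots,g_\sigma)$ with $\sigma\geq 2$ and $g_1$ a nonzerodivisor, an integer $T\geq 1$, and a real number $Z>0$ such that
\[
|H_I(l)/Z-\varphi(\tau)|<\delta
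\]
whenever $\tau\in[0,1]$ and $l$ is an integer with $|l-T(1+\tau)|\leq\sigma+2$.
\end{lemma}
\begin{proof}
Choose a Lipschitz function $\psi\colon\mathbb R\to\mathbb R$ with $\inf\psi>0$ and $|\psi-\varphi|<\delta/3$ on $[0,1]$. Let $L$ be a Lipschitz constant for $\psi$. Choose an integer $p\geq 2+3L/\inf\psi$, and then an integer $T\geq p+4$ with $L(p+4)/T<\delta/3$. Put
\[
\psi_l=\psi(l/T-1),\qquad \pi_l=\binom{l+p-1}{p-1}.
\]
For $0\leq l<3T$ we have
\[
\frac{\psi_{l+1}}{\psi_l}\leq 1+\frac{L}{T\inf\psi}\leq 1+\frac{p-1}{l+1}=\frac{\pi_{l+1}}{\pi_l}.
\]
So for any $Z>0$ the integers $a_l=\lfloor Z\psi_l/\pi_l\rfloor$, $0\leq l\leq 3T$, are non-increasing. Set $a_{3T+1}=0$.

Let $P=k[[x_1,\dots,x_p]]/(x_2,\dots,x_p)^{3T+1}$, with maximal ideal $\p$. This ring is finite and free over $k[[x_1]]$. The $P$-module
\[
Q=\bigoplus_{l=0}^{3T}(P/\p^{l+1})^{\oplus(a_l-a_{l+1})}
\]
satisfies $\length(\p^lQ/\p^{l+1}Q)=a_l\pi_l$ for $0\leq l\leq 3T$. Write $Q=F/K$ with $F$ finite free over $P$. Choose generators $\kappa_0,\dots,\kappa_r$ of $K$ with $r>3T$, allowing repetitions.

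Let $z_1,z_2$ be variables that act on $F$ by zero, and define
\[
Y=\big(P[z_1,z_2]/(z_1,z_2)^{r+1}\ltimes F\big)\big/\big(z_1^iz_2^{r-i}-\kappa_i\mid 0\leq i\leq r\big).
\]
The listed relations are killed by $z_1$, $z_2$ and $F$. Hence $Y=Y_0\oplus\dots\oplus Y_r$ is a graded $P$-algebra in which $Y_i$ is the module of forms of degree $i$ in $z_1,z_2$ for $i<r$, and $Y_r=F$. The forms of degree $r$ span $K\subseteq Y_r$. In particular $Y$ is local, and it is finite and free over $P$. So it is Cohen--Macaulay of dimension one, and $x_1$ is a nonzerodivisor on it.

Let $I=(x_1,\dots,x_p,z_1,z_2)Y$, so that $\sigma=p+2$ and $g_1=x_1$. For $1\leq l\leq r$, the component of $I^l$ in degree $i<r$ is $\p^{l-i}Y_i$, and its component in degree $r$ is $\p^lF+K$. Thus
\[
Y/I^l\cong P[z_1,z_2]/(\p,z_1,z_2)^l\oplus Q/\p^lQ,
\]
and consequently
\[
H_I(l)=\binom{l+p+1}{p+1}+a_l\pi_l\qquad\text{for } 0\leq l\leq 3T.
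\]
This differs from $Z\psi_l$ by an amount that is bounded independently of $Z$. Take $Z$ so large that $|H_I(l)/Z-\psi_l|<\delta/3$ for $0\leq l\leq 3T$. If $|l-T(1+\tau)|\leq p+4$ with $\tau\in[0,1]$, then $0\leq l\leq 3T$ and $|\psi_l-\psi(\tau)|<\delta/3$. The assertion follows.
\end{proof}

The next lemma allows us to add variables. Its main term is a polynomial times a local average of $H_I$, up to the constant $e$. Partial sums of $H_I$ enter only through the error term.

\begin{lemma}\label{product}
Let $(A,\m)$ be a one-dimensional Cohen--Macaulay ring, $I$ an $\m$-primary ideal, $y\in I$ a nonzerodivisor, and $e=\length(A/yA)$. Let $B,D\geq 1$. In $A[[v_1,\dots,v_D]]$, put $\vv=(v_1,\dots,v_D)$ and
\[
J=(I,\vv)^B(y,\vv).
\]
Then for every $j\geq 0$,
\[
H_J(j)=\binom{j+D}{D}\Big(e+\sum_{i=0}^{B-1}H_I(Bj+i)\Big)+\rho(j),
\]
where
\[
0\leq\rho(j)\leq (B+1)\binom{(B+1)(j+1)+D-1}{D-1}\length\big(A/I^{B(j+1)}\big).
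\]
\end{lemma}
\begin{proof}
We have $J^j=\sum I^{Bj-a}y^{j-b}\vv^{a+b}$, summed over $0\leq a\leq Bj$ and $0\leq b\leq j$. So a power series lies in $J^j$ if and only if, for every $n$, its coefficients in degree $n$ lie in the ideal
\[
I_{j,n}=\sum_{a+b\leq n}I^{Bj-a}y^{j-b}\subseteq A.
\]
Since $y\in I$, a summand does not get smaller when $a$ is lowered by one and $b$ is raised by one. Hence
\[
I_{j,n}=\begin{cases} y^{j-n}I^{Bj}&\text{if } n\leq j,\\ I^{(B+1)j-n}&\text{if } n\geq j,\end{cases}
\]
and $H_J(j)=\sum_{n\geq 0}\binom{n+D-1}{D-1}\length(I_{j,n}/I_{j+1,n})$.

For every ideal $\mathfrak a$ of finite colength we have $\length(\mathfrak a/y\mathfrak a)=e$. So for $n\leq j$,
\[
\length(I_{j,n}/I_{j+1,n})=\length\big(I^{Bj}/yI^{B(j+1)}\big)=e+\sum_{i=0}^{B-1}H_I(Bj+i).
\]
Summing over $0\leq n\leq j$ gives the main term.

For $n\geq j+1$, the length of $I_{j,n}/I_{j+1,n}$ is the sum of $H_I(t)$ over
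\[
(B+1)j-n\leq t<(B+1)(j+1)-n.
\]
This sum vanishes for $n\geq(B+1)(j+1)$. Only values $t<B(j+1)$ occur, and each occurs for at most $B+1$ values of $n$. This gives the bound on $\rho(j)$.
\end{proof}

We now combine the constructions.

\begin{proposition}\label{virtual}
Let $d\geq 1$, let $\varphi\colon[0,1]\to[0,\infty)$ be continuous, and let $\delta>0$. There is a ring $A^*$ with a presentation of virtual dimension $d$, one of whose equations is $X_1^b$ with $b\geq 2$, such that
\[
|H_{A^*}(n+i)/Z^*-\varphi(i/w)|<\delta\qquad\text{for } i=0,\dots,w,
\]
for some integers $n\geq 0$ and $w\geq 1/\delta$ and some $Z^*>0$.
\end{proposition}
\begin{proof}
Take $Y$, $I=(g_1,\dots,g_\sigma)$, $T$ and $Z$ from Lemma \ref{curve}, applied with $\delta/2$. Put
\[
e=\length(Y/g_1Y),\qquad h(l)=H_I(l)/e,\qquad \lambda=Z/e.
\]
Since $H_I(l)\leq\length(I^l/g_1I^l)=e$, we have $0\leq h\leq 1$. Furthermore,
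\begin{equation}\label{eq h}
|h(l)-\lambda\varphi(\tau)|<\lambda\delta/2\qquad\text{if }\tau\in[0,1]\text{ and }|l-T(1+\tau)|\leq\sigma+2.
\end{equation}
After repeating equations if necessary, $Y$ has a presentation of virtual dimension $d-D$ for some $D\geq 1$. Fix an integer $B$ with $1/B<\lambda\delta/4$.

Let $q\geq 2$ be an integer, to be chosen large. The constants implied by $O(\cdot)$ below may depend on everything fixed so far, but not on $q$ or on $\tau\in[0,1]$. Define
\[
M=q^3,\qquad s=(\sigma+M+D)^B(D+1),\qquad \beta=Bs,\qquad N=q^2\beta,\qquad \mu=M\beta.
\]
Note that $\mu=qN$, that $Bs\leq N$, and that $B$ divides $N$ and $\mu$.

\medskip
\noindent{\it Step 1: stretching and shifting.} Let
\[
A=Y[I^{1/N}][u_1,\dots,u_M]/(u_1^{2\beta+1},\dots,u_M^{2\beta+1}),
\qquad I'=(y_1,\dots,y_\sigma,u_1,\dots,u_M).
\]
The ring $A$ is finite and free over $Y$, so it is Cohen--Macaulay of dimension one. The element $y_1$ is a nonzerodivisor, and
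\[
e':=\length(A/y_1A)=(2\beta+1)^MN^{\sigma-1}e.
\]
Adjoining each $u_i$ multiplies the Hilbert series by $1+z+\dots+z^{2\beta}$. So Lemma \ref{roots}(1) gives
\[
h'(t):=H_{I'}(t)/e'=\EE\,h\big(\lfloor (t-U-W)/N\rfloor\big).
\]
Here $0\leq U\leq(\sigma-1)(N-1)$, and $W$ is a sum of $M$ independent random variables, each uniform on $\{0,\dots,2\beta\}$. In particular $0\leq h'\leq 1$.

The mean of $W$ is $\mu$, and its variance is at most $M\beta^2=N^2/q$. By Chebyshev's inequality, $|W-\mu|\leq N$ with probability at least $1-1/q$. If this holds and $|t-\mu-NT(1+\tau)|\leq N$, then $\lfloor (t-U-W)/N\rfloor$ is within $\sigma+2$ of $T(1+\tau)$. Thus \eqref{eq h} gives
\begin{equation}\label{eq h'}
|h'(t)-\lambda\varphi(\tau)|\leq\lambda\delta/2+O(1/q)\qquad\text{if }|t-\mu-NT(1+\tau)|\leq N.
\end{equation}
Since $h$ vanishes at negative integers, we also have $h'(t)\leq\Pr(W\leq t)$. Summing this inequality and using $\EE|W-\mu|\leq N$, we obtain
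\begin{equation}\label{eq tail}
\length(A/I'^{\,t})\leq e'\,\EE\max\{t-W,0\}\leq e'(|t-\mu|+N).
\end{equation}

\medskip
\noindent{\it Step 2: adding variables.} Let
\[
J=(I',\vv)^B(y_1,\vv)\subseteq A[[v_1,\dots,v_D]].
\]
This ideal is primary to the maximal ideal, and it has a generating list of length $s$. Put $Z_1=Be'\binom{\mu/B+D}{D}$.

Consider an integer $j$ with $\mu\leq Bj\leq\mu+2TN$. Since $N/\mu=1/q$, we have
\[
\binom{j+D}{D}\Big/\binom{\mu/B+D}{D}=1+O(1/q).
\]
By \eqref{eq tail}, $\length(A/I'^{\,B(j+1)})=O(e'N)$. So the error term in Lemma \ref{product} satisfies $\rho(j)=O(\mu^{D-1}e'N)$. On the other hand, $Z_1\geq Be'(\mu/B)^D/D!$. Hence $\rho(j)/Z_1=O(1/q)$, and Lemma \ref{product} gives
\[
\frac{H_J(j)}{Z_1}=\frac1B+\frac1B\sum_{i=0}^{B-1}h'(Bj+i)+O(1/q).
\]

Now let $\tau\in[0,1]$ and put $j_\tau=(\mu+NT(1+\tau))/B$. Suppose that $j_\tau-s<j\leq j_\tau$. Since $Bs\leq N$, we have $\mu\leq Bj\leq\mu+2TN$, and each $Bj+i$ with $0\leq i<B$ satisfies the hypothesis of \eqref{eq h'}. Therefore
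\[
|H_J(j)/Z_1-\lambda\varphi(\tau)|\leq\lambda\delta/4+\lambda\delta/2+O(1/q).
\]
We fix $q$ so large that
\begin{equation}\label{eq J}
|H_J(j)/Z_1-\lambda\varphi(\tau)|\leq\tfrac78\lambda\delta\qquad\text{if }\tau\in[0,1]\text{ and } j_\tau-s<j\leq j_\tau.
\end{equation}

\medskip
\noindent{\it Step 3: passing to the maximal ideal.} For a large integer $N'$, use the $s$ generators of $J$ to form
\[
A^*=A[[v_1,\dots,v_D]][J^{1/N'}].
\]
We passed from $Y$ to $A^*$ by adjoining variables with one equation each, together with the $D$ variables $v_i$, which have no equations. So $A^*$ has a presentation of virtual dimension $d$, and $u_1^{2\beta+1}$ is one of its equations.

Put $n=N'(\mu+NT)/B$ and $w=N'NT/B$. Let $t=n+i$ with $0\leq i\leq w$, and let $\tau=i/w$. Then $t/N'=j_\tau$, which is bounded independently of $N'$. By Lemma \ref{roots}(1), the number $H_{\yy}(t)/N'^{\,s-1}$ for the ideal $\yy$ of the new roots is an average of values $H_J(j)$ with $j_\tau-s<j\leq j_\tau$. By Lemma \ref{roots}(2),
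\[
(H_{A^*}(t)-H_{\yy}(t))/N'^{\,s-1}\longrightarrow 0\qquad\text{as } N'\to\infty,
\]
uniformly in $i$. Together with \eqref{eq J}, this shows that for large $N'$
\[
\left|\frac{H_{A^*}(n+i)}{N'^{\,s-1}Z_1}-\lambda\varphi(i/w)\right|<\lambda\delta\qquad\text{for } i=0,\dots,w.
\]
For large $N'$ we also have $w\geq 1/\delta$. So we may take $Z^*=\lambda N'^{\,s-1}Z_1$.
\end{proof}

The Main Theorem follows at once.

\begin{theorem}\label{main}
Let $d\geq 1$, let $\varphi\colon[0,1]\to[0,\infty)$ be continuous, and let $\delta>0$. There are infinitely many pairwise non-isomorphic $d$-dimensional isolated complete intersection singularities over $k$, all with the same tangent cone, whose Hilbert function $H$ satisfies
\[
|H(n+i)/Z-\varphi(i/w)|<\delta\qquad\text{for } i=0,\dots,w,
\]
for some integers $n\geq 0$ and $w\geq 1/\delta$ and some $Z>0$.
\end{theorem}
\begin{proof}
Take $A^*$, $n$, $w$ and $Z=Z^*$ from Proposition \ref{virtual}, and apply Proposition \ref{perturb} to $A^*$ with $t_0=n+w+1$.
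\end{proof}

\section{Failure of monotonicity}

In this section we apply Theorem \ref{main} to the problem from the introduction. We first note that the ratios between finitely many values of the Hilbert function can be prescribed to any accuracy.

\begin{corollary}\label{ratios}
Let $d\geq 1$, and let $\lambda_1,\dots,\lambda_r$ and $\delta$ be positive real numbers. There exist a $d$-dimensional isolated complete intersection singularity $R$, integers $n_1<\dots<n_r$, and $Z>0$ such that $|H_R(n_i)/Z-\lambda_i|<\delta$ for all $i$.
\end{corollary}
\begin{proof}
Choose disjoint closed intervals of length $1/(2r)$ in $[0,1]$, numbered from left to right. Let $\varphi\geq 0$ be a continuous function equal to $\lambda_i$ on the $i$-th interval. Apply Theorem \ref{main} with $\min\{\delta,1/(2r)\}$ in place of $\delta$. Then $w\geq 2r$, so each interval contains an integer multiple of $1/w$.
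\end{proof}

In particular, neither large dimension nor normality gives monotonicity, even up to a constant factor.

\begin{corollary}\label{normal}
Let $d\geq 2$, $r\geq 1$ and $C\geq 1$. There is a normal complete intersection domain $R$ of dimension $d$, regular on the punctured spectrum, and there are integers $n_0<n_1<\dots<n_{2r}$ such that
\[
H_R(n_{2i-2})>C\,H_R(n_{2i-1})\quad\text{and}\quad H_R(n_{2i})>C\,H_R(n_{2i-1})
\]
for $i=1,\dots,r$. If $d\geq 4$, then $R$ is factorial.
\end{corollary}
\begin{proof}
Apply Corollary \ref{ratios} with $\delta=1$ to the sequence $2C+1,\,1,\,2C+1,\dots,1,\,2C+1$ of length $2r+1$. The values $H_R(n_i)/Z$ are then alternately greater than $2C$ and less than $2$, which gives the inequalities.

The ring $R$ is Cohen--Macaulay and regular in codimension $d-1\geq 1$, so it is a normal domain by Serre's criterion. A local complete intersection that is factorial in codimension at most three is factorial, by Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}. This proves the last assertion.
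\end{proof}

\begin{remark}
The rings above are completions of local rings of affine schemes over $k$, because Lemma \ref{bertini} produces polynomial equations. Their behavior is stable: by Corollary \ref{frozen}, adding arbitrary terms of order at least $\reg\gr(R)+2$ to the equations leaves the Hilbert function unchanged in every degree.
\end{remark}

\end{document}
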